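\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mA}{\mathbf{A}}\newcommand{\mB}{\mathbf{B}}
\newcommand{\mC}{\mathbf{C}}\newcommand{\mD}{\mathbf{D}}
\newcommand{\mE}{\mathbf{E}}\newcommand{\mF}{\mathbf{F}}
\newcommand{\mG}{\mathbf{G}}\newcommand{\mH}{\mathbf{H}}
\newcommand{\mI}{\mathbf{I}}\newcommand{\mL}{\mathbf{L}}
\newcommand{\mM}{\mathbf{M}}\newcommand{\mP}{\mathbf{P}}
\newcommand{\mQ}{\mathbf{Q}}\newcommand{\mR}{\mathbf{R}}
\newcommand{\mY}{\mathbf{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\opt}{\mathrm{opt}}
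\newcommand{\smax}{\mathrm{smax}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\otilde}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Approximate Max Flow from Polylogarithmically Many Electrical Flows, and a Polynomial Barrier Beyond Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many weighted least-squares solves are needed to solve an $\ell_\infty$ problem. For maximum flow in undirected graphs these solves are electrical flows, and the best bound for algorithms that rely on them alone has been $\otilde(n^{1/3}\mathrm{poly}(1/\eps))$. We reduce it to $O(\eps^{-2}\log^9 m)$. Apart from computing electrical flows, our algorithm only performs coordinatewise operations and sums, and it never inspects the graph.

We also prove that nothing similar is possible for general matrices. Every randomized algorithm for $\ell_\infty$ regression in $d$ variables needs $\widetilde\Omega(d^{1/4})$ high-accuracy solves, however it chooses its weights. The same bound therefore holds for linear programming. Polynomially many solves are needed even for a $d^{1/2-\gamma}$-approximation, for any fixed $\gamma>0$, whereas polylogarithmically many are known to give an $O(\sqrt d)$-approximation.

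The proofs have three main components:
\begin{itemize}
\item A \emph{truncation} of electrical routing that bounds its worst congestion and preserves its average congestion.
\item An $O(\log n)$-competitive oblivious routing, which is optimal, composed of $O(\log^4 m)$ electrical flows and built in nearly linear time. The previous electrical construction used about $\sqrt m$ flows.
\item A chain of constraints, hidden among Gaussian rows, that reweighting and sketching can uncover only a few links at a time.
\end{itemize}
\end{abstract}

\section{Introduction}

Given a subspace $\cV\subseteq\R^m$ and a vector $b$, the \textbf{$\ell_\infty$ regression problem} asks for a vector $f\in b+\cV$ of minimum $\ell_\infty$ norm. When $\cV$ is the space of circulations of an undirected graph with $n$ vertices and $m$ edges, scaled by the capacities, this is the \textbf{maximum flow problem}. Replacing $\ell_\infty$ by a weighted $\ell_2$ norm gives a linear system, which in a graph describes an electrical flow. Reweighted least squares and interior point methods both attack the first problem through a sequence of instances of the second, and their efficiency is governed by the length of that sequence.

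Christiano et al.~\cite{CKMST} approximated maximum flow with $\otilde(n^{1/3}\mathrm{poly}(1/\eps))$ electrical flows. Kelner, Lee, Orecchia and Sidford~\cite{KLOS} attributed the polynomial factor to the mismatch between $\ell_2$ and $\ell_\infty$. Like Sherman~\cite{She13}, they reached almost-linear time by replacing electrical flows in the outer iteration with combinatorial preconditioners. This left open whether the mismatch really forces polynomially many solves. We show that it does not in graphs, and that it does in general.

\begin{itemize}
\item \textbf{Graphs.} A $(1+\eps)$-approximate maximum flow can be found with $O(\eps^{-2}\log^9m)$ electrical flows and $O(m)$ further arithmetic operations per flow (Theorem~\ref{thm:graphs}).
\item \textbf{Localized subspaces.} Let $\lambda$ bound the spectral norm of the entrywise absolute value of every reweighted projection associated with $\cV$. Then $\mathrm{poly}(\lambda,\log m)/\eps^2$ solves suffice (Theorem~\ref{thm:upper}). Graphs have $\lambda=O(\log n)$.
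\item \textbf{General subspaces.} In dimension $d$, an $\alpha$-approximation requires $\widetilde\Omega((d/\alpha^2)^{1/4})$ solves (Theorem~\ref{thm:lower}). Since $\lambda\le1+\sqrt d$, a polynomial dependence on $\lambda$ is unavoidable.
\end{itemize}

Two limitations should be stated. First, approximate maximum flow in an explicitly given graph already takes nearly linear time~\cite{Peng}, and we do not improve that bound. What is new is that a linear system solver is the only tool required. Second, our lower bound uses $m=\mathrm{poly}(d)$ rows and solvers of finite accuracy, and it leaves a gap between $d^{1/4}$ and the best general upper bound, $d^{1/3}$.

\subsection{Related Work}

\paragraph{\bf Reweighted least squares}
The exponent $1/3$ of~\cite{CKMST} was obtained again by acceleration~\cite{LRS} and extended to general regression~\cite{CMMP}. Jambulapati, Liu and Sidford~\cite{JLS} gave a bound of $\otilde(d^{1/3}\eps^{-2/3})$ solves in dimension $d$. An approximate John ellipsoid, computable with polylogarithmically many solves~\cite{CCLY}, gives an $O(\sqrt d)$-approximation. Linear programs can be solved to high accuracy with $\otilde(\sqrt d)$ solves~\cite{LS}.

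\paragraph{\bf Oblivious routing}
R\"acke~\cite{Racke} achieved the optimal competitive ratio $O(\log n)$ in polynomial time. The construction of~\cite{KLOS} has ratio $n^{o(1)}$ and takes almost-linear time. Cut-based congestion approximators can be built in nearly linear time~\cite{RST,Peng}, most recently with quality $O(\log^2n\log\log n)$ for one commodity~\cite{HMR}.

The work closest to our upper bound is that of Goranci, Henzinger, R\"acke, Sachdeva and Sricharan~\cite{GHRSS}. They average about $\sqrt m$ electrical routings, in time $\otilde(m^{3/2})$, to obtain ratio $O(\log^2n)$. From them we take the combination of multiplicative weights, Cauchy sketches and localization. Our contribution is to remove the $\sqrt m$ width of that method.

\paragraph{\bf Localization}
Schild, Rao and Srivastava~\cite{SRS} proved $\lambda=O(\log^2n)$ for graphs, which already suffices for a polylogarithmic bound. The sharp estimate $O(\log n)$, proved with heat kernels and entropy, is due to Gurel-Gurevich, Nachmias and Sachdeva~\cite{GNS}. The appendix gives such a proof for completeness.

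\paragraph{\bf Lower bounds}
Iteration lower bounds are known for classes of path-following methods~\cite{TY,AGV}. Oracle lower bounds are known for ball oracles~\cite{Ball}, and for deterministic algorithms that solve matrix games by matrix-vector products~\cite{KS}. We know of no earlier polynomial bound that allows arbitrary weighted solves. Our instance uses a chain in the tradition of Nemirovski and Nesterov~\cite{Nesterov}. The likelihood-ratio treatment of adaptive Gaussian queries is in the spirit of~\cite{SER}.

\subsection{Our Approach}

As observed in~\cite{KLOS}, it is enough to find a linear map with small $\ell_\infty$ operator norm that sends each flow to a flow with the same demands, and that depends only on those demands. We call such a map a routing.

\subsubsection*{Improving a routing}
For any weights on the edges, localization gives an electrical routing whose weighted \emph{mean square} congestion is at most $\lambda^2$. A few edges may still have congestion $\sqrt m$. Suppose we already have a mediocre routing $\mF$. We discard the electrical flow on the bad edges and let $\mF$ repair conservation.

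The discarded flow can be very large. However, the demand left for $\mF$ is also the original demand minus the demand met by the flow we kept, and both of these are small. This bounds the worst congestion. To bound the average cost of the repair, we add that cost to the resistances in advance. Multiplicative weights now converges in $\mathrm{poly}(\lambda,\log m)$ rounds.

The improved routing calls $\mF$ only \emph{once}. We can therefore repeat the improvement $O(\log m)$ times, while deforming an easy capacity vector into the true one, and the cost of applying the routing grows only additively.

\subsubsection*{Hiding a chain}
On a tall matrix, a weighted solve can be simulated by reading $\otilde(d)$ rows and making polylogarithmically many matrix-vector products. We plant constraints which force $\ip{u_j}{x}\approx\ip{u_{j-1}}{x}$ for secret directions $u_1,\dots,u_N$. The rows of link $j$ are too rare to be found by sampling, and they look Gaussian until the algorithm multiplies by a vector correlated with $u_{j-1}$ or $u_j$. Each product thus uncovers at most one link.

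\section{Preliminaries}

\textbf{General Notation:} Inequalities between vectors are coordinatewise, and $|\mM|$ is the entrywise absolute value of $\mM$. We write $\norm\cdot$ for the Euclidean norm and the spectral norm. The $\ell_\infty$ operator norm is $\norm{\mM}_\infty=\norm{|\mM|\one}_\infty$. The orthogonal projection onto a subspace $X$ is $\mP_X$. High probability means $1-m^{-C}$ for any chosen constant $C$. We count arithmetic operations on real numbers.

\textbf{Regression and Flows:} Let $\opt(b)=\min\{\norm f_\infty:f\in b+\cV\}$. Consider a connected graph with incidence matrix $\mB\in\R^{m\times n}$ and capacity matrix $\mC=\diag(c)$. Take $\cV=\mC^{-1}\ker\mB^T$, and let $\mC b$ be any unit $s$-$t$ flow. Then the maximum flow value is $1/\opt(b)$.

\textbf{Least Squares:} For resistances $r\in\R^m_{>0}$ let $\mR=\diag(r)$ and $\norm v_r^2=v^T\mR v$. Let $\mE_rv$ be the minimizer of $\norm f_r$ over $f\in v+\cV$. In a graph, this is the electrical flow with the same demands as $v$. The matrix $\mQ_r=\mR^{1/2}\mE_r\mR^{-1/2}$ is an orthogonal projection, so $\mE_r^T=\mR\mE_r\mR^{-1}$.

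\begin{definition}[Oracle]
An \emph{$\eta$-oracle} for $\cV$ takes $r\in\R^m_{>0}$ and $v\in\R^m$ and returns some $f\in v+\cV$ with $\norm{f-\mE_rv}_r\le\eta\norm{\mE_rv}_r$.
\end{definition}

For graphs, a call takes time $\otilde(m\log(1/\eta))$~\cite{KOSZ}.

\textbf{Localization:} The \emph{localization constant} of $\cV$ is $\lambda(\cV)=\sup_r\norm{|\mQ_r|}$. Bounding the spectral norm by the Frobenius norm gives $\lambda(\cV)\le\min\{\sqrt m,1+\sqrt{\dim\cV}\}$. Rescaling the coordinates does not change $\lambda(\cV)$, and an oracle for $\cV$ provides one for every rescaling. In the upper bounds, $\lambda\in[1,\sqrt m]$ is a known bound on $\lambda(\cV)$.

\begin{theorem}[Localization~\cite{SRS,GNS}]\label{thm:local}
The circulation space of a connected graph on $n\ge2$ vertices has localization constant at most $2\ln n$.
\end{theorem}

\textbf{Routings:} A matrix $\mF\in\R^{m\times m}$ is a \emph{routing} if $\mF\cV=\{0\}$ and $\mF v\in v+\cV$ for all $v$. Every $\mE_r$ is a routing, and any two routings satisfy $\mF\mF'=\mF$. The \emph{ratio} of $\mF$ for capacities $c>0$ is
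\[
\rho_c(\mF)=\max_e\,(|\mF|c)_e/c_e .
\]
Thus $\rho_{\one}(\mF)=\norm\mF_\infty$. In a graph, $\mF v$ depends only on $\mB^Tv$, so $\mF$ is a linear oblivious routing, and $\rho_c(\mF)$ is its competitive ratio for all multicommodity demands~\cite[Section 4.1]{KLOS}.

\textbf{Sketching:} We estimate congestions with Indyk's sketch~\cite{Indyk}.

\begin{fact}\label{fact:sketch}
Let $\mM\in\R^{m\times m}$, $a\ge0$ and $\zeta>0$. From $O(\log m)$ products with $\mM$, each with $\ell_\infty$ error at most $\zeta/3$, we can compute a vector $z$ that with high probability satisfies $|\mM|a\le z\le2|\mM|a+\zeta\one$.
\end{fact}

\begin{proof}
Multiply $\mM$ by $(a_e\xi_e)_e$, where the $\xi_e$ are independent standard Cauchy variables. Coordinate $e$ of the product is distributed as $(|\mM|a)_e$ times a standard Cauchy variable. With high probability, the median of $O(\log m)$ absolute values is within a factor $\sqrt2$ of $(|\mM|a)_e$. The errors move this median by at most $\zeta/3$. Add $\zeta/3$ and multiply by $\sqrt2$.
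\end{proof}

We call $z$ a \emph{$\zeta$-estimate} of $|\mM|a$. Every estimate uses fresh randomness, and we condition on all of them being correct.

\section{Solving Max-Flow Using a Routing}

The following theorem is proved in Section~\ref{sec:routing}.

\begin{theorem}[Routing Construction]\label{thm:routing}
There is an absolute constant $C$ such that the following holds for $\zeta\in(0,1)$ and $\eta\le\zeta\exp(-C\log^2m)$. With $O(\lambda^4\log^5m)$ calls to an $\eta$-oracle we can construct, with high probability, a routing $\mF$ with $\norm\mF_\infty\le43\lambda$.

The products $\mF v$ and $\mF^Tv$ can be computed to $\ell_\infty$ error $\zeta\norm v_\infty$ with $O(\lambda^2\log^2m)$ calls, and the computed value of $\mF v$ lies in $v+\cV$. The remaining work is $O(m)$ per call.
\end{theorem}

To pass from a routing to a nearly optimal solution we use the soft-max reduction of~\cite{KLOS}. We give a Frank--Wolfe version, which makes the effect of solver errors easy to check.

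\begin{theorem}[Regression]\label{thm:upper}
For $\eps\in(0,1)$ there is a randomized algorithm that with high probability finds $f\in b+\cV$ with $\norm f_\infty\le(1+\eps)\opt(b)$. It makes
\[
O\!\left(\lambda^4\log^5m+\eps^{-2}\lambda^6\log^3m\right)
\]
calls to an $\eta$-oracle with $\log(1/\eta)=O(\log^2(m/\eps))$, and does $O(m)$ further work per call.
\end{theorem}

\begin{proof}
Write $\opt=\opt(b)$. Replace $b$ by the oracle's answer to $(\one,b)$, so that $\norm b_\infty\le2\sqrt m\,\opt$. If $b=0$ we are done. Otherwise take $\mF$ from Theorem~\ref{thm:routing}, with $\zeta$ a sufficiently large constant power of $\eps/m$, and let $\alpha=43\lambda$.

Let $f^*$ be optimal. Since $\mF b=\mF f^*$, the $\ell_\infty$ norm $R$ of the computed value of $\mF b$ satisfies $\opt\le R\le2\alpha\,\opt$. Set $t=\eps R/(8\alpha\ln2m)$ and
\[
\smax_t(f)=t\ln\sum_e\left(e^{f_e/t}+e^{-f_e/t}\right),\qquad g(x)=\smax_t\big(x+\mF(b-x)\big).
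\]
We have $\norm f_\infty\le\smax_t(f)\le\norm f_\infty+\eps\,\opt/4$. Also, $\nabla\smax_t$ is $(1/t)$-Lipschitz from $\ell_\infty$ to $\ell_1$~\cite[Section 3.4]{KLOS}. Taking $x=f^*$ shows that the minimum $g^*$ of $g$ over the cube $\norm x_\infty\le R$ is at most $(1+\eps/4)\opt$.

Start at $x_0=0$ and iterate $x_{i+1}=(1-\gamma_i)x_i-\gamma_iR\,\mathrm{sign}(z_i)$, where $\gamma_i=2/(i+2)$ and $z_i$ is the computed value of $\nabla g(x_i)$. By the choice of $\zeta$ we have $2R\norm{z_i-\nabla g(x_i)}_1\le\eps\,\opt/4$. With $\Lambda=4(1+\alpha)^2R^2/t$, smoothness and convexity give
\[
g(x_{i+1})-g^*\le(1-\gamma_i)\big(g(x_i)-g^*\big)+\gamma_i^2\Lambda/2+\gamma_i\eps\,\opt/4 .
\]
By induction, $g(x_i)-g^*\le2\Lambda/(i+2)+\eps\,\opt/4$ for $i\ge1$. After $O(\alpha^4\eps^{-2}\log m)$ steps this is at most $\eps\,\opt/2$.

Output the computed value of $x_i+\mF(b-x_i)$. It lies in $b+\cV$, and its evaluation error is at most $\eps\,\opt/4$. Each step uses one product with $\mF$ and one with $\mF^T$.
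\end{proof}

Theorems~\ref{thm:local}, \ref{thm:routing} and~\ref{thm:upper} give our result for graphs.

\begin{theorem}[Graphs]\label{thm:graphs}
In a connected undirected graph with arbitrary positive capacities, $O(\eps^{-2}\log^9m)$ electrical flow computations suffice to find a $(1+\eps)$-approximate maximum flow with high probability.

Moreover, in $\otilde(m)$ time we can construct, with high probability, an $O(\log n)$-competitive linear oblivious routing that is applied by computing $O(\log^4m)$ electrical flows.
\end{theorem}

\section{Oblivious Routing from Electrical Flows}\label{sec:routing}

We first improve a given routing on average (Section~\ref{sec:trunc}) and then on every edge (Section~\ref{sec:mwu}). Next we find capacities for which a good routing is known (Section~\ref{sec:start}), and finally we combine these steps (Section~\ref{sec:together}). The matrices below are defined using the exact operators $\mE_r$. The oracle is used only to evaluate them.

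\subsection{Truncating an Electrical Routing}\label{sec:trunc}

Let $\mF$ be a routing and let $\mY$ be any matrix with $\mY\cV=\{0\}$. The \emph{completion} of $\mY$ by $\mF$ is
\[
\mF[\mY]=\mY+\mF(\mI-\mY).
\]
This is a routing, because it vanishes on $\cV$ and $\mF[\mY]-\mI=(\mF-\mI)(\mI-\mY)$ has image in $\cV$. It is an affine function of $\mY$.

\begin{lemma}[Truncation]\label{lem:trunc}
Let $\mF$ be a routing with $\norm\mF_\infty\le\alpha$, where $\alpha\ge1$, and let $p\in\R^m$ be a probability vector. Using two estimates, we can find resistances $r\in[1/m,5]^m$ and a diagonal $0/1$ matrix $\mD$ such that $\mF'=\mF[\mD\mE_r]$ satisfies
\[
\norm{\mF'}_\infty\le7\alpha^2\lambda\qquad\text{and}\qquad p^T|\mF'|\one\le10\lambda .
\]
\end{lemma}

\begin{proof}
Let $s=|\mF|^Tp$, so that $\norm s_1\le\alpha$. Let $\hat s$ be a $(1/m)$-estimate of $s$, and set
\[
r=p+\hat s/\alpha+\one/m .
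\]
Then $r\ge p$, $r\ge s/\alpha$ and $\norm r_1\le5$. Let $\ell=|\mE_r|\one$. Since $\mR^{1/2}\ell=|\mQ_r|\mR^{1/2}\one$, localization and Cauchy--Schwarz give
\begin{equation}\label{eq:moments}
\sum_er_e\ell_e^2\le5\lambda^2,\qquad\sum_er_e\ell_e\le5\lambda .
\end{equation}
Let $\hat\ell$ be a $1$-estimate of $\ell$, and let $Z=\{e:\hat\ell_e>3\alpha\lambda\}$. Then $\ell_e\le3\alpha\lambda$ outside $Z$, and $\ell_e>\alpha\lambda$ on $Z$. Let $\mD$ be zero on $Z$ and one elsewhere.

We bound $\mF'$ using two different expressions for it. First, $\norm{\mD\mE_r}_\infty\le3\alpha\lambda$, so the definition of the completion gives
\[
\norm{\mF'}_\infty\le3\alpha\lambda+\alpha(1+3\alpha\lambda)\le7\alpha^2\lambda .
\]
Second, $\mF=\mF\mE_r$, so $\mF'=\mD\mE_r+\mF(\mI-\mD)\mE_r$. By~\eqref{eq:moments},
\[
p^T|\mF'|\one\le p^T\ell+\sum_{e\in Z}s_e\ell_e
\le5\lambda+\alpha\sum_{e\in Z}r_e\ell_e
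\le5\lambda+\frac{\alpha}{\alpha\lambda}\sum_er_e\ell_e^2\le10\lambda .\qedhere
\]
\end{proof}

\subsection{From Average to Maximum Congestion}\label{sec:mwu}

\begin{center}
\begin{tabular}{|l|}
\hline
\textbf{Improve}\\
\hline\hline
Input: a routing $\mF$ with $\norm\mF_\infty\le\alpha$.\\
\hline
1. Let $\omega=15\alpha^2\lambda$, $T=\lceil15\alpha^2\ln m\rceil$ and $y=\one$.\\
2. For $t=1,\dots,T$:\\
3. \quad Apply Lemma~\ref{lem:trunc} with $p=y/\norm y_1$, and let $\mY_t=\mD\mE_r$.\\
4. \quad Let $g_t$ be a $1$-estimate of $|\mF[\mY_t]|\one$.\\
5. \quad Multiply each $y_e$ by $\exp(g_{t,e}/\omega)$.\\
6. Output $\mF[\mY]$, where $\mY=\frac1T\sum_t\mY_t$.\\
\hline
\end{tabular}
\end{center}

\begin{lemma}\label{lem:improve}
The output of \textbf{Improve} is a routing of norm $\norm{\mF[\mY]}_\infty\le43\lambda$. It, or its transpose, can be applied with $T$ oracle calls and one product with $\mF$ or $\mF^T$.
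\end{lemma}

\begin{proof}
By Lemma~\ref{lem:trunc}, $0\le g_t\le\omega\one$ and $p^Tg_t\le21\lambda$. Since $e^x\le1+2x$ on $[0,1]$, each round multiplies $\norm y_1$ by at most $\exp(42\lambda/\omega)$. Comparing a single $y_e$ with $\norm y_1$ at the end gives
\[
\frac1T\sum_tg_{t,e}\le42\lambda+\frac{\omega\ln m}{T}\le43\lambda .
\]
The completion is affine, so $\mF[\mY]$ is the average of the $\mF[\mY_t]$. Hence $|\mF[\mY]|\one\le\frac1T\sum_tg_t\le43\lambda\one$.

To apply the output to $v$, compute $z=\mY v$ and return $z+\mF(v-z)$. To apply its transpose, compute $z=\mF^Tv$ and return $z+\mY^T(v-z)$.
\end{proof}

\subsection{Capacities with a Known Routing}\label{sec:start}

Instead of fitting a routing to the capacities, we begin by fitting capacities to the routing $\mE_\one$.

\begin{lemma}\label{lem:start}
With $O(\log^2m)$ oracle calls we can find $c$ with $\one\le c\le O(\sqrt m)\one$ and $\rho_c(\mE_\one)\le4\lambda$.
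\end{lemma}

\begin{proof}
Let $\mM=|\mE_\one|$, so that $\norm\mM\le\lambda$. Put $x_0=\one$, and let $x_{i+1}$ be a $1/(4\sqrt m)$-estimate of $\mM x_i/(4\lambda)$. Then $\norm{x_{i+1}}\le\norm{x_i}/2+1/4$, and therefore $\norm{x_i}\le2^{-i}\sqrt m+1/2$.

For $k=\lceil\log_2(2\sqrt m)\rceil$ we get $\norm{x_k}\le1$, so $\mM x_k\le\lambda\one$. The vector $c=\sum_{i=0}^kx_i$ lies in the required range, and
\[
\mM c\le4\lambda\sum_{i=1}^kx_i+\lambda\one\le4\lambda c .\qedhere
\]
\end{proof}

\subsection{Putting It All Together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:routing}]
Take $c$ from Lemma~\ref{lem:start}. Choose an integer $J=O(\log m)$ with $J\ge1$ and $2^J\ge\norm c_\infty$, and set $c^{(j)}_e=c_e^{1-j/J}$. Then $c^{(J)}=\one$ and $c^{(j-1)}/2\le c^{(j)}\le c^{(j-1)}$.

We construct routings $\mF_j$ with $\rho_{c^{(j)}}(\mF_j)\le43\lambda$, beginning with $\mF_0=\mE_\one$. Given $\mF_{j-1}$, we have $\rho_{c^{(j)}}(\mF_{j-1})\le86\lambda$. Rescale the coordinates so that $c^{(j)}$ becomes $\one$, run \textbf{Improve} with $\alpha=86\lambda$, and scale back. The result is $\mF_j$, and we output $\mF_J$.

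Here $T=O(\lambda^2\log m)$. By Lemma~\ref{lem:improve}, a product with $\mF_j$ or $\mF_j^T$ takes $1+jT=O(\lambda^2\log^2m)$ calls. The construction has $JT$ rounds, each using $O(\log m)$ such products,%
for a total of $O(\lambda^4\log^5m)$ calls.

It remains to account for oracle errors. All capacities and resistances lie between $m^{-O(1)}$ and $m^{O(1)}$, so every $\mE_r$ and every $\mY$ that occurs has norm $m^{O(1)}$. Evaluating $\mF_jv$ or $\mF_j^Tv$ passes through $O(\log m)$ levels, and each level multiplies vectors and errors by $m^{O(1)}$. The total error is thus at most $\eta\exp(O(\log^2m))\norm v_\infty$.

With high probability the sketch vectors have entries of size $m^{O(1)}$, and the estimates tolerate errors of size $m^{-O(1)}$. So the stated $\eta$ suffices for Fact~\ref{fact:sketch}. The analysis uses the estimates only through that fact, so errors do not accumulate between rounds.

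Finally, the same computed vector $z$ appears in both terms of $z+\mF_{j-1}(v-z)$. By induction on $j$, the computed value of $\mF_jv$ lies exactly in $v+\cV$.
\end{proof}

\section{A Lower Bound for General Subspaces}

We now allow unlimited computation between oracle calls, and arbitrary positive resistances.

\begin{theorem}[Lower Bound]\label{thm:lower}
For every $\gamma>0$ there is $c>0$ such that the following holds for all large $d$. Let $1\le\alpha\le d^{1/2-\gamma}$, $\eta\in(0,1/2)$ and $m=d^{10}+1$. Consider a randomized algorithm that accesses $\cV$ through at most
\[
c\,\frac{(d/\alpha^2)^{1/4}}{\log^3(d/\eta)}
\]
oracle calls. There are a $d$-dimensional subspace $\cV\subseteq\R^m$, a vector $b$ and an $\eta$-oracle for which, with probability more than $1/2$, the algorithm fails to output $f\in b+\cV$ with $\norm f_\infty\le\alpha\,\opt(b)$.
\end{theorem}

The subspace will be the column space of a random matrix $\mA\in\R^{m\times d}$. A \emph{right query} returns $\mA x$ for a chosen $x$, and a \emph{left query} returns $\mA^Ty$ for a chosen $y$. Reading a row is a left query. We prove the bound by reducing to this query model, so it also holds if the algorithm may spend calls on products with $\mA$ and $\mA^T$.

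\subsection{From Solves to Matrix Queries}

\begin{lemma}\label{lem:simulate}
Let $\mA$ have rank $d$. A call to an $\eta$-oracle can be answered correctly with probability $1-m^{-1}$ using $O(\log^2m+\log(1/\eta))$ right queries and, in expectation, $O(d\log^2m+\log(1/\eta))$ left queries.
\end{lemma}

\begin{proof}
Given $(r,v)$, let $\hat\mA=\mR^{1/2}[\mA\ \ v]$. We first find $\mH$ with $\frac12\hat\mA^T\hat\mA\preceq\mH\preceq\frac32\hat\mA^T\hat\mA$. We use the repeated halving algorithm of Cohen et al.~\cite{CLMMPS}, which we recall in order to count its queries.

Let $S_0=[m]$, and let $S_{i+1}$ be a uniformly random half of $S_i$. Stop when at most $d+1$ rows remain, and read them. Suppose $\mH_{i+1}$ approximates the Gram matrix of the rows in $S_{i+1}$ in the above sense. Give a row $a$ of $\hat\mA$ in $S_i$ the score $\min\{1,2a^T\mH_{i+1}^\dagger a\}$ if $a$ is in the image of $\mH_{i+1}$, and the score $1$ otherwise. These scores bound the leverage scores within $S_i$ from above, and their expected sum is $O(d)$~\cite[Theorem 1]{CLMMPS}.

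All scores can be approximated within a constant factor by $O(\log m)$ right queries. We multiply by $\mH_{i+1}^{\dagger/2}g$ for Gaussian vectors $g$, and by one Gaussian vector in $\ker\mH_{i+1}$. Leverage score sampling then reads $O(d\log m)$ rows in expectation and produces $\mH_i$, with failure probability at most $m^{-3}$. There are $O(\log m)$ levels, and we take $\mH=\mH_0$.

Let $x$ minimize $(x,1)^T\mH(x,1)$. Then $\norm{v+\mA x}_r^2\le3\norm{\mE_rv}_r^2$, and so $\norm{v+\mA x-\mE_rv}_r^2\le2\norm{\mE_rv}_r^2$ by orthogonality. Let $\mH'$ be the leading $d\times d$ block of $\mH$. The update
\[
x\leftarrow x-\tfrac12(\mH')^{-1}\mA^T\mR(v+\mA x)
\]
uses one query of each kind and multiplies $\norm{v+\mA x-\mE_rv}_r$ by at most $2/3$. After $O(\log(1/\eta))$ updates, return $v+\mA x$.
\end{proof}

\subsection{The Hard Instance}

Set $m'=d^{10}$ and
\[
\beta=2\alpha\sqrt{\ln m},\qquad N=\left\lfloor\tfrac18(d/\beta^2)^{1/4}\right\rfloor,\qquad B=8N\beta,\qquad\kappa=2B\sqrt N .
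\]
Then $d^{\Omega(1)}\le N\le d^{1/4}$ and
\begin{equation}\label{eq:dim}
16\kappa^2N=4096N^4\beta^2\le d .
\end{equation}
Choose the following independently:
\begin{itemize}
\item a matrix $\mG\in\R^{m'\times d}$ with standard Gaussian entries;
\item vectors $u_0,\dots,u_N\sim\mathcal N(0,\mI/d)$ in $\R^d$;
\item uniform indices $I_{j,k}\in[m']$, for $j\in[N]$ and $k\in[d]$.
\end{itemize}
Writing $e_i$ for the $i$th basis vector, define
\[
\delta_j=\kappa(u_j-u_{j-1}),\qquad\mM_j=\mG+\sum_{i\le j}\sum_{k=1}^de_{I_{i,k}}\delta_i^T .
\]
The matrix $\mA$ consists of a row $\kappa u_0^T$, indexed by $0$, followed by $\mM_N$. It has rank $d$ almost surely. The vector $b$ is $-B$ in coordinate $0$ and zero elsewhere. We reveal $u_0$ to the algorithm, so that only $\mM_N$ is unknown.

\begin{lemma}\label{lem:forced}
With probability $1-o(1)$, every $x$ with $\norm{b+\mA x}_\infty\le\alpha\,\opt(b)$ satisfies $\norm x\le2\beta$ and $\kappa\ip{u_N}{x}\ge2\beta$.
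\end{lemma}

\begin{proof}
By standard Gaussian concentration, the following all hold with probability $1-o(1)$:
\begin{enumerate}
\item The indices $I_{j,k}$ are distinct, and the Gram matrix of $u_0,\dots,u_N$ is at least $\mI/2$.
\item The submatrix $\mG'$ of rows that are not among the $I_{j,k}$ satisfies $\norm{\mG'x}_\infty\ge\norm x/2$ for all $x$. (Bound its smallest singular value.)
\item For each $j$, the average $\bar g_j$ of the rows $I_{j,1},\dots,I_{j,d}$ of $\mG$ has norm at most $2$.
\end{enumerate}
Let $x^*$ be the shortest vector with $\kappa\ip{u_j}{x^*}=B$ for all $j$. By (1), $\norm{x^*}^2\le2(N+1)B^2/\kappa^2\le1$. The residual $b+\mA x^*$ is zero in coordinate $0$ and equals $\mG x^*$ elsewhere. Since $x^*$ is independent of $\mG$, we have $\opt(b)\le2\sqrt{\ln m}$ with probability $1-o(1)$.

Hence any $x$ as in the statement has $\norm{b+\mA x}_\infty\le\beta$, and (2) gives $\norm x\le2\beta$. Averaging the rows of link $j$ and using (3) gives $|\ip{\delta_j}{x}|\le\beta+\norm{\bar g_j}\norm x\le5\beta$. Row $0$ gives $\kappa\ip{u_0}{x}\ge B-\beta$. Therefore $\kappa\ip{u_N}{x}\ge B-\beta-5N\beta\ge2\beta$.
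\end{proof}

\subsection{Hiding One Row}

Right queries reveal a little about every row, and left queries can reveal everything about a few rows. The next lemma shows that the two together still cannot detect one planted row.

\begin{lemma}\label{lem:onerow}
Let $\delta\in\R^d$ and $\sigma\ge\max\{1,\norm\delta\}$. Consider a deterministic algorithm that makes at most $q$ queries, and whose right queries always span a space $X$ with $\norm{\mP_X\delta}\le1$. Let $I$ be uniform in $[m']$. Then the transcripts of the algorithm on $\mG$ and on $\mG+e_I\delta^T$ have total variation distance at most $7\sigma q/\sqrt{m'}$.
\end{lemma}

\begin{proof}
We may assume that the right queries are orthonormal, and likewise the left queries. At step $t$, let $X$ and $Y$ be the spans of the earlier right and left queries. On input $\mM$, the new information is $z_t=\mP_{Y^\perp}\mM x$ for a right query $x$, and $z_t=\mP_{X^\perp}\mM^Ty$ for a left query $y$.

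Let $P_0$ be the law of the transcript for $\mM=\mG$, and let $P_i$ be its law for $\mM=\mG+e_i\delta^T$. Under $P_0$, given the past, $z_t$ is a standard Gaussian in $Y^\perp$ or $X^\perp$ respectively. Under $P_i$ its mean is shifted by
\[
\mu_{t,i}=\ip\delta x\,\mP_{Y^\perp}e_i\quad\text{(right query)},\qquad\mu_{t,i}=y_i\,\mP_{X^\perp}\delta\quad\text{(left query)}.
\]

\emph{Removing rows that have been examined.} Say that $i$ is \emph{exposed} once a left query is announced that makes $\sigma^2\norm{\mP_Ye_i}^2>1$, where $Y$ now includes that query. At most $\sigma^2q$ indices are ever exposed. Define $\widetilde P_i$ like $P_i$, except that $\mu_{t,i}$ is replaced by zero from the exposing query onward.

The modified shifts satisfy $\norm{\mu_{t,i}}\le1$ and $\sum_t\norm{\mu_{t,i}}^2\le2$, because each kind of query contributes at most $1$ to the sum. The likelihood ratio of $\widetilde P_i$ with respect to $P_0$ after $t$ steps is
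\[
L_{t,i}=\prod_{s\le t}\exp\left(\ip{\mu_{s,i}}{z_s}-\norm{\mu_{s,i}}^2/2\right).
\]
Since $L_{t,i}^2\exp(-\sum_{s\le t}\norm{\mu_{s,i}}^2)$ is a $P_0$-martingale, $\Ex_0L_{t,i}^2\le e^2$.

The laws $P_i$ and $\widetilde P_i$ agree until $i$ is exposed. By Cauchy--Schwarz, their distance is at most
\[
\widetilde P_i(i\text{ is exposed})\le e\sqrt{P_0(i\text{ is exposed})} .
\]
By concavity, the average of this bound over $i$ is at most $e\sigma\sqrt{q/m'}$.

\emph{Averaging over the remaining rows.} Let $L_t=\frac1{m'}\sum_iL_{t,i}$. Given the past, the $P_0$-expectation of $L_t^2-L_{t-1}^2$ is
\[
\frac1{m'^2}\sum_{i,k}L_{t-1,i}L_{t-1,k}\left(e^{\ip{\mu_{t,i}}{\mu_{t,k}}}-1\right)
\le\frac2{m'^2}\sum_{i,k}L_{t-1,i}L_{t-1,k}\,|\ip{\mu_{t,i}}{\mu_{t,k}}| .
\]
For a right query, the matrix of these absolute inner products is entrywise at most $|\mP_{Y^\perp}|$, whose spectral norm is at most $1+\sqrt q$. For a left query it is entrywise at most $\sigma^2|y||y|^T$. In both cases its norm is at most $2\sigma^2q$.

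Summing over $t$ gives $\Ex_0L_q^2-1\le4e^2\sigma^2q^2/m'$. So the average of the $\widetilde P_i$ is within distance $\frac12(\Ex_0L_q^2-1)^{1/2}\le e\sigma q/\sqrt{m'}$ of $P_0$. Adding the two bounds proves the lemma.
\end{proof}

\subsection{Putting It All Together}

Fix a deterministic algorithm that knows $u_0$ and makes at most $2d^2$ queries, exactly $N$ of which are right queries. Let $X_j$ be the span of its first $j$ right queries. Let $\tau_j$ be its transcript up to the announcement of right query $j+1$. Thus $\tau_j$ contains the answers to only $j$ right queries, but it determines $X_{j+1}$.

\begin{lemma}\label{lem:chain}
When the algorithm is run on $\mM_N$, we have $\norm{\mP_{X_N}u_N}\le1/(2\kappa)$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
If a space $X$ of dimension at most $N$ is independent of $u_j$, then~\eqref{eq:dim} gives
\begin{equation}\label{eq:overlap}
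\Pr\left[\norm{\mP_Xu_j}>1/(2\kappa)\right]\le\Pr\left[\chi^2_N>4N\right]\le e^{-N/2}.
\end{equation}
For $j\in[N]$, let $\theta_j$ be the total variation distance between the laws of $(u_0,\dots,u_N,\tau_{j-1})$ on the inputs $\mM_{j-1}$ and $\mM_j$. Put $\theta_0=0$. We claim that
\begin{equation}\label{eq:recursion}
\theta_j\le\theta_{j-1}+2e^{-N/2}+O(d^{-3/2}).
\end{equation}

Run the algorithm until $\tau_{j-1}$ is complete, with two exceptions. \emph{Halt} at the start if $\norm{\delta_j}>\sqrt d$. Also halt before answering any right query that would make the projection of $\delta_j$ onto the span of the right queries longer than $1$.

The matrix $\mM_j$ is obtained from $\mM_{j-1}$ by planting $d$ rows one at a time. For each of these steps, condition on all the $u_i$ and on all the other planted indices. The other planted terms are then known and can be added to the answers, so Lemma~\ref{lem:onerow} applies with $\sigma=\sqrt d$ and $q=2d^2$. Hence the joint laws of the $u_i$ and the halted transcript, on $\mM_{j-1}$ and on $\mM_j$, differ by at most
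\[
d\cdot7\sqrt d\cdot2d^2/d^5=14d^{-3/2}.
\]
It follows that $\theta_j$ is at most $14d^{-3/2}$ plus the probability of halting on $\mM_{j-1}$.

By~\eqref{eq:dim}, $\norm{\delta_j}>\sqrt d$ has probability $e^{-\Omega(d)}$. Any other halt requires $u_j$ or $u_{j-1}$ to have a projection longer than $1/(2\kappa)$ onto $X_{j-1}$. This is impossible for $j=1$, so let $j\ge2$.

On $\mM_{j-1}$ the transcript is independent of $u_j$, so~\eqref{eq:overlap} bounds the probability for $u_j$. The event for $u_{j-1}$ is determined by $u_{j-1}$ and $\tau_{j-2}$. Its probability therefore changes by at most $\theta_{j-1}$ if we replace the input by $\mM_{j-2}$. On that input the transcript is independent of $u_{j-1}$, and~\eqref{eq:overlap} applies again. This proves~\eqref{eq:recursion}.

Summing gives $\theta_N=o(1)$. The event in the lemma is determined by $u_N$ and $\tau_{N-1}$, and on $\mM_{N-1}$ it fails with probability at most $e^{-N/2}$ by~\eqref{eq:overlap}.
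\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let the oracle answer as in Lemma~\ref{lem:simulate}, except that it returns $\mE_rv$ whenever that answer would be invalid. This is always an $\eta$-oracle, and with probability $1-o(1)$ the exception never occurs.

For small enough $c$, simulating all the calls takes at most $N-1$ right queries and $O(Nd)$ left queries in expectation. By Markov's inequality, it takes at most $d^2$ left queries with probability $1-o(1)$. Stop the simulation if it would exceed this number.

If the output $f$ lies in $b+\cV$, then $f=b+\mA x$ for a unique $x$. Almost surely we can recover $x$ by reading $d$ more rows. Make $x$ the next right query, and pad with zero queries to reach $N$ right queries.

After fixing the random bits of the algorithm and the simulation, Lemma~\ref{lem:chain} applies. With probability $1-o(1)$ we have $x\in X_N$ and hence $\kappa|\ip{u_N}{x}|\le\norm x/2$. By Lemma~\ref{lem:forced}, an $\alpha$-approximate solution would satisfy $\kappa\ip{u_N}{x}\ge2\beta\ge\norm x$, and these two inequalities are incompatible.

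The algorithm thus succeeds with probability $o(1)$ on a random instance. Averaging gives a fixed instance and oracle on which it fails with probability more than $1/2$.
\end{proof}

\appendix
\section{Localization of Electrical Flows}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $w_e=1/r_e$ and $\mL=\mB^T\mR^{-1}\mB$, so that $\mQ_r=\mR^{-1/2}\mB\mL^\dagger\mB^T\mR^{-1/2}$. The matrix $|\mQ_r|$ is symmetric and nonnegative. It therefore suffices to bound $x^T|\mQ_r|x$ for unit vectors $x>0$.

Let $\pi_v=\frac12\sum_{e\ni v}x_e^2$, which is a probability distribution on the vertices, and let $\mD=\diag(\pi)$. The heat kernel $\mH_t=e^{-t\mD^{-1}\mL}\mD^{-1}$ is symmetric, has positive entries for $t>0$, and satisfies $\mH_{2t}=\mH_t\mD\mH_t$. Its column $h_t^v$ satisfies $\sum_u\pi_uh^v_t(u)=1$ and tends to $\one$ as $t\to\infty$. Diagonalizing $\mD^{-1/2}\mL\mD^{-1/2}$ gives
\[
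\mB\mL^\dagger\mB^T=\int_0^\infty\mB\mH_t\mB^T\,dt=2\int_0^\infty\sum_v\pi_v\,(\mB h^v_t)(\mB h_t^v)^T\,dt .
\]
Consequently,
\[
x^T|\mQ_r|x\le2\sum_v\pi_v\int_0^\infty\Big(\sum_ex_e\sqrt{w_e}\,|(\mB h_t^v)_e|\Big)^2dt .
\]
Write $h=h_t^v$, and let $\bar h_e$ be the average of $h$ over the two endpoints of $e$. Then $\sum_ex_e^2\bar h_e=1$. Use Cauchy--Schwarz, and then the fact that the logarithmic mean is at most the arithmetic mean. The integrand is at most
\[
\sum_ew_e\frac{(\mB h)_e^2}{\bar h_e}\le\sum_ew_e(\mB h)_e(\mB\ln h)_e=-\frac{d}{dt}\sum_u\pi_uh(u)\ln h(u).
\]
The last sum equals $\ln(1/\pi_v)$ at $t=0$ and tends to $0$ as $t\to\infty$. Hence $x^T|\mQ_r|x\le2\sum_v\pi_v\ln(1/\pi_v)\le2\ln n$.
\end{proof}

\end{document}
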